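\documentclass[a4paper,11pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amssymb,amsthm,cite}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\oX}{\overline X}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Uniqueness for the fixed-energy inverse scattering problem on asymptotically hyperbolic surfaces}
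\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,g)$ be a connected orientable asymptotically hyperbolic surface. We prove that its scattering matrix at any single energy $E>1/4$ determines $(X,g)$ up to isometry. The topology, the conformal structure, and the metric near infinity are all unknown, and cone points of arbitrary angle are allowed. When a potential is present, with local $L^p$ singularities for some $p>1$, the only obstruction to uniqueness is conformal invariance. Following C\^arstea and Wang, we average a product of Bukhgeim solutions over the center of the phase. We show that every averaged Born term decays at a power rate. This rate allows us to truncate the inverse-square singularity created by the hyperbolic end. A Carleman estimate removes the truncation error and also recovers the conformal structure.
\end{abstract}

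\section{Introduction}

\subsection{Setting and main result}

Let $\oX$ be a compact, connected, orientable smooth surface with interior $X$ and nonempty boundary $\Sigma$, and let $x$ be a defining function of $\Sigma$. A smooth metric $g_0$ on $X$ is \emph{asymptotically hyperbolic} if $x^2g_0$ extends to a smooth metric on $\oX$ for which $|dx|=1$ on $\Sigma$. Writing $\Delta_g$ for the nonnegative Laplacian, we consider
\begin{equation}\label{eq}
 (\Delta_g+V-E)u=0\quad\text{in }X,\qquad E=\tfrac14+\lambda^2,\quad \lambda\in\R\setminus\{0\}.
\end{equation}
The question is whether the asymptotics of the solutions, for one value of $E$, determine the surface. We show that they do, even for singular metrics.

Call the pair $(g,V)$ \emph{admissible} if the following conditions hold for some $p>1$.
\begin{itemize}
\item $g=\kappa g_0$, where $g_0$ is smooth and asymptotically hyperbolic, $\kappa\in L^p_\loc(X)$ is positive almost everywhere, and $\kappa=1$ near $\Sigma$.
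\item $V$ is real, $\kappa V\in L^p_\loc(X)$, and near $\Sigma$ the function $V$ is smooth up to the boundary, with $V|_\Sigma=0$.
\end{itemize}
Since the Dirichlet integral is conformally invariant, we interpret \eqref{eq} for $u\in H^1_\loc(X)$ as
\begin{equation}\label{weak}
 \int_X\langle du,dv\rangle_{g_0}\dd\mathrm{vol}_{g_0}+\int_X(V-E)\,uv\dd\mathrm{vol}_g=0,
 \qquad v\in C_0^\infty(X).
\end{equation}
At a cone point of angle $2\pi\nu$, the factor $\kappa$ is comparable to $|z|^{2\nu-2}$ in a conformal coordinate. Thus every angle is admissible, and small angles require $p$ close to $1$.

Fix a metric $h$ on $\Sigma$. Since $\Sigma$ is one-dimensional, $x$ can be chosen so that $x^2g_0$ induces $h$, and we always make this choice. For each $f\in C^\infty(\Sigma)$ there is exactly one solution of \eqref{eq} which near $\Sigma$ has the form
\begin{equation}\label{expansion}
 u=x^{1/2-i\lambda}U_-+x^{1/2+i\lambda}U_+,\qquad U_\pm\in C^\infty(\oX),
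\end{equation}
with $U_-|_\Sigma=f$; see Lemma~\ref{lem-direct}. The \emph{scattering matrix} is the operator
\[
 S(\lambda):C^\infty(\Sigma)\longrightarrow C^\infty(\Sigma),\qquad S(\lambda)f=U_+|_\Sigma .
\]
It depends on $x$ only through $h$. Our result is the following.

\begin{thm}\label{main-thm}
Let $\oX_1,\oX_2$ be surfaces as above with the same boundary $(\Sigma,h)$, and let $(g_j,V_j)$ be admissible on $X_j$. If
\[
 S_1(\lambda)=S_2(\lambda)\qquad\text{for one }\lambda\in\R\setminus\{0\},
\]
then there is a conformal diffeomorphism $\Psi:\oX_1\to\oX_2$, equal to the identity on $\Sigma$, such that
\begin{equation}\label{gauge}
 \Psi^*\bigl((E-V_2)\dd\mathrm{vol}_{g_2}\bigr)=(E-V_1)\dd\mathrm{vol}_{g_1}.
\end{equation}
\end{thm}

Conversely, any such $\Psi$ preserves \eqref{weak} and the normalization of $x$, and hence the scattering matrix. The theorem therefore describes all the information contained in $S(\lambda)$.

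\begin{cor}\label{main-cor}
Under the assumptions of Theorem~\ref{main-thm}, the following hold almost everywhere.
\begin{enumerate}
\item[(a)] If $V_1=0$ and $V_2=0$, then $\Psi^*g_2=g_1$.
\item[(b)] If $(\oX_1,g_1)=(\oX_2,g_2)$, then $V_1=V_2$.
\item[(c)] If the scattering matrices also agree at a second energy $E'>1/4$, then $\Psi^*g_2=g_1$ and $V_2\circ\Psi=V_1$.
\end{enumerate}
\end{cor}

\subsection{Background and related work}

The direct theory is due to Mazzeo and Melrose and to Mazzeo \cite{MM,Mazzeo}; see also \cite{JSB,GZ}. With data at all energies, the inverse problem is well understood. S\'a Barreto showed that the scattering matrix then determines the manifold and the metric \cite{SB}. Hora and S\'a Barreto treated partial data \cite{HSB}, and Isozaki, Kurylev, and Lassas treated surfaces with cone points \cite{IKL}. These proofs use the wave equation and the boundary control method, neither of which is available at one energy.

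The fixed-energy problem is the counterpart at infinity of the anisotropic Calder\'on problem. Joshi and S\'a Barreto proved that, outside a countable set of energies, one scattering matrix determines the Taylor series of the metric at $\Sigma$ \cite{JSB}. Global results have been obtained for special geometries. Isozaki considered potentials on hyperbolic manifolds of dimension at least three \cite{Isozaki}, and Guillarmou and S\'a Barreto considered Einstein manifolds \cite{GSB}. In two dimensions, Daud\'e, Kamran, and Nicoleau proved uniqueness for Liouville surfaces with two asymptotically hyperbolic ends, by separation of variables \cite{DKN}. To our knowledge, the problem for general asymptotically hyperbolic surfaces has remained open, even for smooth metrics on the disc.

More is known on compact surfaces with boundary. Lassas and Uhlmann, and then Belishev, recovered the conformal class from the Cauchy data of harmonic functions \cite{LU,Belishev}. Bukhgeim recovered a potential in a planar domain using complex geometrical optics (CGO) solutions with quadratic phase \cite{Bukhgeim}. Guillarmou and Tzou extended this to a known Riemann surface \cite{GT}, and C\^arstea, Liimatainen, and Tzou recovered the conformal class and a smooth potential together \cite{CLT}. For potentials on known surfaces with Euclidean ends, see \cite{GST}. In dimensions three and higher, smooth anisotropic uniqueness on compact manifolds has recently been announced \cite{OpenAI}.

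The compact results apply to our problem if the two structures are assumed to coincide near infinity. Without that assumption they agree only to infinite order at $\Sigma$, and there is no interior curve on which their Cauchy data are known to match. Nor can one work directly on $\oX$. There \eqref{eq} is a Schr\"odinger equation whose potential behaves like $-E/x^2$ and is not integrable.

Our treatment of the interior comes from the paper of C\^arstea and Wang on planar $L^p$ potentials, $p>1$ \cite{CW}. Feizmohammadi proved the same planar theorem by another method \cite{Feiz}. C\^arstea and Wang integrate the orthogonality relation over the center of Bukhgeim's phase, discard a tail of the Born series, and show that each remaining term tends to zero. Averages and mean-square estimates in the center had appeared earlier in \cite{BIY,Tejero,BTW}. The range $p>4/3$ of \cite{BTW} corresponds to cone angles larger than $\pi/2$. The convergence of the Born terms in \cite{CW} carries no rate. We need a rate, and we prove one in Proposition~\ref{prop-born}.

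Theorem~\ref{main-thm} settles the fixed-energy problem for orientable surfaces that are smooth at infinity. We do not treat nonorientable surfaces, cusps, or data on part of $\Sigma$.

\subsection{Strategy of the proof}

There are three steps.

\paragraph{Solutions of polynomial growth.}
Boundary-layer solutions show that the two equations agree to infinite order at $\Sigma$, for every real $\lambda\ne0$. As a result, the data control all solutions that grow at most like a power of $1/x$. We may then include a large power of a defining function in our Carleman weights, as in \cite{Mazzeo}. This factor absorbs the potential $-E/x^2$, uniformly over all subharmonic weights.

\paragraph{The conformal structure.}
Let $\varphi_j$ be harmonic on $X_j$, with the same boundary values. We construct a solution on $X_1$ of size $e^{\tau\varphi_1}$ and show that the matching solution on $X_2$ has size at most $e^{\tau\varphi_2}$, up to a fixed power of $\tau$. The two solutions remain close up to distance $M\tau^{-1}\log\tau$ from $\Sigma$, for every $M$. This forces $\varphi_1$ and $\varphi_2$ to have the same normal derivative, and \cite{LU} applies. The use of Carleman estimates to reduce to harmonic Cauchy data is in the spirit of \cite{CLT}.

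\paragraph{Averaging with a rate.}
We set the potentials to zero within distance $\tau^{-\eps/2}$ of $\Sigma$ and construct CGO solutions for the truncated equations. These are within $O(\tau^{-2})$ of true solutions in a weighted norm, but the truncated potentials have $L^p$ norm of order $\tau^\eps$. Integration over the center bounds each Born term by its absolute kernel, as in \cite{CW}. We interpolate this bound with a decaying one for bounded potentials. The resulting factor $\tau^{-\gamma}$ offsets the growth when $\eps$ is small.

\subsection{Organization}

Section~\ref{sec-notation} fixes notation, and Section~\ref{sec-weighted} proves the weighted estimates. Section~\ref{sec-data} compares the two equations at infinity, and Section~\ref{sec-conformal} identifies the conformal structures. Sections~\ref{sec-cgo} and~\ref{sec-born} construct the CGO solutions and estimate the averaged Born terms. The main results are deduced in Section~\ref{sec-final}.

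\section{Notation and elementary tools}\label{sec-notation}

\subsection{Standing notation}

Decreasing $p$, we assume $1<p<2$, and we put $p^*=2p/(2-p)>2$. Choose an orientation. The conformal class of $x^2g_0$ realizes $\oX$ as a smoothly bounded compact subset of an open Riemann surface $X'$. By the theorem of Gunning and Narasimhan \cite{GN}, there is a holomorphic function $Z:X'\to\C$ with no critical points.

We use $Z$ as a local coordinate everywhere. The operators $\partial$, $\db$, and $\Delta=4\partial\db$, the measure $\mathrm dA$, and all discs and norms refer to the flat metric $|dZ|^2$. We write $\|\cdot\|_t$ for the norm of $L^t(X)$. Equation \eqref{weak} becomes
\[
 Pu:=(-\Delta+q)u=0,\qquad q\dd A=(V-E)\dd\mathrm{vol}_g .
\]
The density $Pu\dd A$ does not depend on $Z$. The potential $q$ is real, belongs to $L^p_\loc(X)$, and is $O(x^{-2})$ near $\Sigma$. Solutions belong to $W^{2,p}_\loc(X)$, so they are continuous.

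Let $\varrho$ solve $\Delta\varrho=-1$ with $\varrho|_\Sigma=0$. By Hopf's lemma, $\varrho$ is a smooth defining function of $\Sigma$. Moreover,
\begin{equation}\label{rho}
 \Delta(-\log\varrho)=\frac{|\nabla\varrho|^2+\varrho}{\varrho^2}\ge \frac{c}{\varrho^{2}}.
\end{equation}

A function is \emph{flat} if, near $\Sigma$, it is smooth up to the boundary and vanishes on $\Sigma$ to infinite order. Let $\cF$ be the space of flat functions in $L^p_\loc(X)$. A solution of $Pu=0$ is \emph{tempered} if $|u|\le C\varrho^{-K}$ for some $K$. By interior elliptic estimates, each derivative of a tempered solution satisfies a bound of the same kind near $\Sigma$.

\subsection{Collar coordinates}

Let $\theta$ be an arclength parameter for $h$ on each component of $\Sigma$. The Cauchy--Riemann equation with boundary value $\theta$ can be solved in Taylor series at $\Sigma$. By Borel's lemma, $\theta$ therefore extends to a smooth map $\theta+iy$ which is conformal to infinite order at $\Sigma$, with $y>0$ inside. Then $y=x+O(x^2)$, and $y^2g=d\theta^2+dy^2$ on $\Sigma$.

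In a collar of $\Sigma$ we write densities as multiples of $\mathrm d\theta\dd y$. This multiplies $P$ by a smooth positive function, and gives
\begin{equation}\label{collar}
 P=-\partial_\theta^2-\partial_y^2-\frac{E}{y^2}+\frac{b(\theta,y)}{y}+B .
\end{equation}
Here $b$ is smooth up to $y=0$, and $B$ is a formally symmetric second-order operator with flat coefficients. For two surfaces with the same boundary, we identify their collars through $(\theta,y)$. The letter $\chi$ denotes a smooth function of $y$, supported in the collar and equal to one near $y=0$.

\subsection{Cauchy transforms and the center average}

Let $G$ be the Dirichlet Green operator of $X$, with $\Delta G=I$, and put
\[
 T=4\partial G,\qquad \wt T=4\db G .
\]
Then $\db T=\partial\wt T=I$. By standard elliptic theory, $T$ and $\wt T$ are bounded from $L^t$ to $W^{1,t}$ for $1<t<\infty$, and from $H^{-1}=(H^1_0)'$ to $L^2$. Their kernels are bounded by $C/d(z,z')$, where $d$ is the distance on $\oX$. If $J$ is the integral operator with kernel $1/d(z,z')$, then Young's inequality gives
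\begin{equation}\label{J}
 J^2:L^t(X)\longrightarrow L^\infty(X)\qquad\text{for every }t>1.
\end{equation}

For $\eta\in C_0^\infty(\C)$ and $\tau>0$, let
\[
 E_\tau\eta(c)=\frac\tau\pi\int_\C e^{i\tau\re(c-w)^2}\eta(w)\dd^2w .
\]
The following facts are the basis of the averaging in \cite[Section~2]{CW}.

\begin{lem}\label{lem-average}
We have $\|E_\tau\eta\|_{L^\infty}\le C_\eta$, and $E_\tau\eta\to\eta$ uniformly as $\tau\to\infty$. If $c_0,\dots,c_n\in\C$ and the signs $\sigma_0,\dots,\sigma_n\in\{\pm1\}$ have sum one, then
\begin{equation}\label{signed}
 \left|\frac\tau\pi\int_\C \exp\Bigl(i\tau\sum_\nu\sigma_\nu\re(c_\nu-w)^2\Bigr)\eta(w)\dd^2w\right|\le C_\eta .
\end{equation}
\end{lem}

\begin{proof}
The operator $E_\tau$ is the Fourier multiplier with symbol $e^{-i(\xi_1^2-\xi_2^2)/(4\tau)}$. Since $\widehat\eta\in L^1$, the first two assertions follow. With $c=\sum\sigma_\nu c_\nu$, the difference $\sum\sigma_\nu(c_\nu-w)^2-(c-w)^2$ is independent of $w$. Hence the left side of \eqref{signed} equals $|E_\tau\eta(c)|$.
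\end{proof}

\section{Weighted estimates}\label{sec-weighted}

\subsection{The Carleman estimate}

We apply the weighted $\db$ inequality of Carleman and H\"ormander \cite{Hormander} twice. The $L^p$ part of the potential is removed by a positive multiplier and the similarity principle, a device also used in \cite{KSW}.

\begin{prop}\label{prop-carleman}
There are $N_0\ge3$ and $C$ with the following property. If $N\ge N_0$ and $\Theta\in C^\infty(\oX)$ is subharmonic, then
\begin{equation}\label{carleman}
 \|\varrho^{-N}e^{\Theta}W\|_2\le C\|\varrho^{2-N}e^{\Theta}PW\|_2
\end{equation}
for every flat $W\in W^{2,p}_\loc(X)$ with $PW\in L^2_\loc(X)$.
\end{prop}

\begin{proof}
For a smooth real function $\Xi$ on $X$, the operator $L=\db-\db\Xi$ satisfies $[L^*,L]=\frac12\Delta\Xi$. Consequently,
\[
 \frac12\int_X(\Delta\Xi)\,e^{2\Xi}|H|^2\dd A\le\|e^{\Xi}\db H\|_2^2,\qquad H\in C_0^\infty(X).
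\]
Taking $\Xi=\Theta-n\log\varrho$ with $n\ge1$ and using \eqref{rho}, we get
\begin{equation}\label{first-order}
 c\sqrt n\,\|\varrho^{-n-1}e^\Theta H\|_2\le\|\varrho^{-n}e^\Theta\db H\|_2 .
\end{equation}
Cutting off and mollifying extends this to every $H\in H^1_\loc(X)$ such that $\varrho^{-K}H\in L^2$ for all $K$.

Write $q=q'+q''$ with real summands, where $|q'|\le C_1\varrho^{-2}$ and $q''$ has compact support and small $L^p$ norm. The equation $\omega=1+G(q''\omega)$ is solved by contraction in $C(\oX)$. It gives a real function with
\[
 \Delta\omega=q''\omega,\qquad \tfrac12\le\omega\le2,\qquad\|\nabla\omega\|_{p^*}\le C .
\]
Since $q$ is real, we may assume that $W$ is real. Put $v=W/\omega$ and $H=\omega\,\partial v\in W^{1,p}_\loc$. A direct computation gives
\[
 \db H+\frac{\partial\omega}{\omega}\,\overline H=\tfrac14(\Delta-q'')W=\tfrac14(q'W-PW).
\]
Let $\mu=(\partial\omega/\omega)\overline H/H$ where $H\ne0$, and $\mu=0$ elsewhere. Then $\beta=T\mu\in W^{1,p^*}$ is bounded, with a bound independent of $W$, and
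\[
 \db(e^\beta H)=\tfrac14e^\beta(q'W-PW)\in L^2_\loc .
\]
In particular $e^\beta H\in H^1_\loc$. Apply \eqref{first-order} to $e^\beta H$ with $n=N-2$, and to $v$ with $n=N-1$. Since $|\db v|=|\partial v|$, this yields
\[
 c(N-2)\|\varrho^{-N}e^\Theta W\|_2\le\|\varrho^{2-N}e^\Theta PW\|_2+C_1\|\varrho^{-N}e^\Theta W\|_2 .
\]
The last term is finite, and it is absorbed when $N$ is large.
\end{proof}

\subsection{Solvability and pointwise bounds}

\begin{lem}\label{lem-solve}
Let $N$ and $\Theta$ be as in Proposition~\ref{prop-carleman}. If $\varrho^Ne^{-\Theta}F\in L^2(X)$, there is $r\in W^{2,p}_\loc(X)$ with $Pr=F$ and
\begin{equation}\label{solve}
 \|\varrho^{N-2}e^{-\Theta}r\|_2\le C\|\varrho^Ne^{-\Theta}F\|_2 .
\end{equation}
Furthermore, let $\varphi\in C^\infty(\oX)$ be real and $\tau\ge1$. Every $r\in W^{2,p}_\loc(X)$ satisfies
\begin{equation}\label{pointwise}
 |r|\le C\tau\varrho^{1-N}e^{\tau\varphi}
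 \bigl(\|\varrho^{N-2}e^{-\tau\varphi}r\|_2+\|\varrho^Ne^{-\tau\varphi}Pr\|_2\bigr),
\end{equation}
where the constant also depends on $N$ and on an upper bound for $\|\nabla\varphi\|_\infty$.
\end{lem}

\begin{proof}
Replace $q''$ in the preceding proof by $q''\mathbf 1_{\{|q''|\le n\}}$. The constants in \eqref{carleman} are uniform in $n$. Applying that estimate on $C_0^\infty(X)$ and using the Hahn--Banach theorem, we obtain solutions $r_n\in H^2_\loc$ of the modified equations which satisfy \eqref{solve}. They are bounded in $W^{2,p}_\loc$ by interior estimates. A subsequence converges locally uniformly to the required $r$.

For \eqref{pointwise}, let $D$ be the disc of radius $\ell=c\varrho(z)/\tau$ centered at $z$. On $D$, the functions $\varrho$ and $e^{\tau\varphi}$ vary by bounded factors. After rescaling $D$ to the unit disc, the potential has bounded $L^p$ norm. The local boundedness estimate therefore gives
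\[
 |r(z)|\le C\bigl(\ell^{-1}\|r\|_{L^2(D)}+\ell\,\|Pr\|_{L^2(D)}\bigr),
\]
and \eqref{pointwise} follows.
\end{proof}

Adding a logarithmic pole to the weight, as is usual in the $L^2$ theory of $\db$, gives solutions that nearly attain their upper bound at a prescribed point.

\begin{lem}\label{lem-peak}
Let $\varphi\in C^\infty(\oX)$ be real and harmonic. For large $\tau$ and every $z_*\in X$ with $\varrho(z_*)\ge1/\tau$, there is a solution of $Pu=0$ such that
\[
 |u|\le C\tau^7\varrho^{1-N_0}e^{\tau\varphi}\quad\text{in }X,
 \qquad
 \|e^{-\tau\varphi}u\|_{L^2(D(z_*,\tau^{-7}))}\ge c\tau^{-7}.
\]
The constants do not depend on $\tau$ or $z_*$.
\end{lem}

\begin{proof}
We may assume $\varphi(z_*)=0$. Put $N=N_0$, $\varrho_*=\varrho(z_*)$, and $D=D(z_*,\tau^{-2})$. After rescaling $D$ to the unit disc, the potential tends to zero in $L^p$. Hence the solution of $Pv=0$ in $D$ with boundary value $1$ satisfies
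\[
 \|v-1\|_{L^\infty(D)}+\|\nabla v\|_{L^2(D)}\le\tfrac12 .
\]
Let $\zeta\in C_0^\infty(D)$ be a rescaled cutoff, equal to one on the concentric disc of half the radius. Then $F=P(\zeta v)$ is supported in the remaining annulus, and $\|F\|_2\le C\tau^2$.

Set $\delta=\tau^{-7}$ and
\[
 \Theta=\tau\varphi+\log\bigl(|Z-Z(z_*)|^2+\delta^2\bigr).
\]
This function is subharmonic, and $e^{-\Theta}\le C\tau^4$ on $\supp F$. Lemma~\ref{lem-solve} gives $r$ with $Pr=F$ and
\[
 \|\varrho^{N-2}e^{-\Theta}r\|_2\le C\varrho_*^N\tau^6 .
\]
Let $u=\zeta v-r$. Since $e^{-\Theta}\ge ce^{-\tau\varphi}$ on $X$, the upper bound follows from \eqref{pointwise}. On $D(z_*,\delta)$ we have $e^{-\Theta}\ge c\delta^{-2}$, so
\[
 \|r\|_{L^2(D(z_*,\delta))}\le C\delta^2\varrho_*^2\tau^6\le C\delta/\tau .
\]
The norm of $\zeta v$ on the same disc is at least $\delta/2$. This proves the lower bound.
\end{proof}

\section{The scattering data at infinity}\label{sec-data}

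\subsection{The direct problem}

Let $\cR$ consist of the functions $u\in W^{2,p}_\loc(X)$ which have the form \eqref{expansion} near $\Sigma$, and write $u_\pm=U_\pm|_\Sigma$. Replacing $x$ by $y$ changes neither $\cR$ nor $u_\pm$. By \eqref{collar},
\begin{equation}\label{indicial}
 P\bigl(y^{1/2\pm i\lambda+k}c(\theta)\bigr)
 =-k(k\pm2i\lambda)\,y^{-3/2\pm i\lambda+k}c(\theta)+\text{higher powers of }y .
\end{equation}
The coefficient vanishes for $k=0$ and for no integer $k\ge1$. This has three consequences. First, for each $f\in C^\infty(\Sigma)$, Borel's lemma gives $u\in\cR$ with $u_-=f$ and $Pu\in\cF$. Second, if $u\in\cR$, $Pu\in\cF$, and $u_+=u_-=0$, then $u$ is flat. Third, $Pu=O(y^{-1/2})$ near $\Sigma$ for every $u\in\cR$, and integration by parts gives
\begin{equation}\label{green}
 \int_X(vPu-uPv)=2i\lambda\int_\Sigma(u_+v_--u_-v_+)\dd\theta,\qquad u,v\in\cR .
\end{equation}

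We use the following theorem of Mazzeo--Melrose and Mazzeo \cite{MM,Mazzeo}; see also \cite[Section~3]{GZ}. If $g'$ is a smooth asymptotically hyperbolic metric, $\lambda\in\R\setminus\{0\}$, and $F\in C^\infty(\oX)$ is flat, then $(\Delta_{g'}-E)u=F$ has a solution $u\in x^{1/2+i\lambda}C^\infty(\oX)$.

\begin{lem}\label{lem-direct}
Let $(g,V)$ be admissible.
\begin{enumerate}
\item[(i)] For $F\in\cF$ there is a unique $RF\in\cR$ with $P(RF)=F$ and $(RF)_-=0$.
\item[(ii)] For $f\in C^\infty(\Sigma)$ there is a unique $\cP f\in\cR$ with $P(\cP f)=0$ and $(\cP f)_-=f$. The operator $Sf=(\cP f)_+$ is symmetric for the bilinear pairing on $\Sigma$. For some $K_0$,
\begin{equation}\label{poisson}
 |\cP f|\le C\varrho^{1/2}\|f\|_{C^{K_0}} .
\end{equation}
\item[(iii)] If $F\in\cF$ and $\int_XF\,\cP f=0$ for all $f$, then $RF$ is flat, and $\int_XFu=0$ for every tempered solution $u$.
\end{enumerate}
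\end{lem}

\begin{proof}
Suppose $u\in\cR$, $Pu=0$, and $u_-=0$. Formula \eqref{green} with $v=\bar u$ gives $u_+=0$. Thus $u$ is flat, and $u=0$ by Proposition~\ref{prop-carleman}. This proves both uniqueness assertions.

Choose a smooth asymptotically hyperbolic metric $g'$, conformal to $g_0$, which equals $(1-V/E)g_0$ near $\Sigma$. Let $P'$ be the operator associated with the pair $(g',0)$. Then $P=P'+q_c$, where $q_c\in L^p$ is supported in a compact set $Y\subset X$.

The theorem quoted above, together with an interior parametrix, proves (i) for $P'$. Call the solution operator $R'$. It is symmetric by \eqref{green}, so the closed graph theorem shows that $R':L^p(Y)\to W^{2,p}_\loc(X)$ is continuous. Hence $q_cR'$ is compact on $L^p(Y)$. The operator $I+q_cR'$ is injective by the uniqueness just proved, and is therefore invertible. We obtain (i) by setting
\[
 RF=R'(F+F'),\qquad F'=-(I+q_cR')^{-1}q_cR'F .
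\]

For (ii), take $u\in\cR$ with $u_-=f$ and $Pu\in\cF$, and put $\cP f=u-R(Pu)$. Formula \eqref{green} gives the symmetry of $S$ and the identity
\begin{equation}\label{duality}
 \int_XF\,\cP f=2i\lambda\int_\Sigma(RF)_+f\dd\theta,\qquad F\in\cF .
\end{equation}
By \eqref{duality}, the map $\cP:C^\infty(\Sigma)\to\varrho^{1/2}L^\infty(X)$ has closed graph. This proves \eqref{poisson}.

In (iii), identity \eqref{duality} gives $(RF)_+=0$, so $RF$ is flat. For a tempered solution $u$ we can then integrate by parts without boundary terms, and $\int Fu=\int(RF)Pu=0$.
\end{proof}

\subsection{Agreement to infinite order}

From now on we assume the hypotheses of Theorem~\ref{main-thm} and write $S=S_1(\lambda)=S_2(\lambda)$. Objects belonging to $X_j$ carry the index $j$. The next statement is a two-dimensional version of the result of \cite{JSB}. We prove it in order to exclude exceptional energies.

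\begin{prop}\label{prop-flat}
The function $b_1-b_2$ is flat. Thus $P_1-P_2$ has flat coefficients in the collar.
\end{prop}

\begin{proof}
\noindent\emph{The model equation.}
Let $\cA$ be the space of smooth functions $U(\theta,t)$, $t>0$, with two properties. Near $t=0$ they have the form $t^{1/2-i\lambda}U_-+t^{1/2+i\lambda}U_+$, with $U_\pm$ smooth up to $t=0$. As $t\to\infty$ they decay rapidly, together with all derivatives. The operator
\[
 L_0=-\partial_t^2+1-\frac E{t^2}
\]
annihilates the Bessel functions $\mathsf i(t)=\sqrt t\,I_{i\lambda}(t)$ and $\mathsf k(t)=\sqrt t\,K_{i\lambda}(t)$. The function $\mathsf k$ is real and nonzero, and it belongs to $\cA$.

For every $F\in t^{-1}\cA$, the equation $L_0U=F$ has a solution in $\cA$. Indeed, solving in Taylor series as in \eqref{indicial} reduces the problem to the case where $F$ is flat at $t=0$. In that case we take
\[
 U=\mathsf k(t)\int_0^t\mathsf i\,F\dd t'+\mathsf i(t)\int_t^\infty\mathsf k\,F\dd t' .
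\]
This procedure does not enlarge the support in $\theta$.

\smallskip\noindent\emph{Boundary-layer solutions.}
With $y=\eps t$, formula \eqref{collar} becomes
\[
 \eps^2e^{\mp i\theta/\eps}(P_j-B_j)e^{\pm i\theta/\eps}
 =L_0\mp2i\eps\partial_\theta-\eps^2\partial_\theta^2+\eps t^{-1}b_j(\theta,\eps t).
\]
Fix an integer $M$ and a real smooth function $c(\theta)$ supported in a small arc. Use the upper sign for $j=1$ and the lower sign for $j=2$. Expanding $b_j$ in Taylor series and solving successively, we obtain
\[
 v_j=\chi(y)e^{\pm i\theta/\eps}\sum_{m=0}^M\eps^mU_{j,m}(\theta,y/\eps),
 \qquad U_{j,m}\in\cA,\quad U_{j,0}=c(\theta)\mathsf k(t).
\]
The terms involving $B_j$ or derivatives of $\chi$ are $O(\eps^\infty)$. Therefore $v_j\in\cR$ and
\[
 |P_jv_j|\le C\eps^{M-1}y^{-1/2},\qquad |v_j|\le C\eps^{-1/2}y^{1/2},\qquad
 \|v_{j,-}\|_{C^{K_0}}\le C\eps^{-K_0-1/2}.
\]

\smallskip\noindent\emph{Comparison.}
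Apply \eqref{green} to $v_j$ and $\cP_jf$. By the symmetry of $S$ and \eqref{poisson},
\[
 \left|\int_\Sigma(v_{j,+}-Sv_{j,-})f\dd\theta\right|\le C\eps^{M-1}\|f\|_{C^{K_0}} .
\]
Take $f=v_{2,-}$ for $j=1$ and $f=v_{1,-}$ for $j=2$, and subtract. The terms containing $S$ cancel, so
\[
 \int_\Sigma(v_{1,+}v_{2,-}-v_{1,-}v_{2,+})\dd\theta=O(\eps^{M-K_0-2}).
\]
Now apply \eqref{green} for $P_1$ to the pair $v_1,v_2$, and write $P_1v_2=P_2v_2+(P_1-P_2)v_2$. We find
\begin{equation}\label{layer-identity}
 \iint\frac{b_1-b_2}{y}\,v_1v_2\dd\theta\dd y=O(\eps^{M-K_0-2}).
\end{equation}

Suppose that $b_1-b_2=y^k\beta(\theta)+O(y^{k+1})$ for some $k\ge0$. The left side of \eqref{layer-identity} is then
\[
 \eps^k\int_\Sigma\beta c^2\dd\theta\int_0^\infty t^{k-1}\mathsf k(t)^2\dd t+O(\eps^{k+1}).
\]
The integral in $t$ is positive, and it is finite because $\mathsf k^2=O(t)$ at zero. Choosing $M>k+K_0+2$ gives $\int\beta c^2\dd\theta=0$ for every $c$. Hence $\beta=0$, and induction on $k$ finishes the proof.
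\end{proof}

\subsection{Matching tempered solutions}

\begin{prop}\label{prop-match}
For every tempered solution $u$ of $P_1u=0$ on $X_1$, there is a tempered solution $u'$ of $P_2u'=0$ on $X_2$ such that $u'-u$ is flat in the collar.
\end{prop}

\begin{proof}
By Proposition~\ref{prop-flat}, the function
\begin{equation}\label{commutator}
 P_2(\chi u)=[P_2,\chi]u+\chi(P_2-P_1)u
\end{equation}
belongs to $\cF$ on $X_2$. Fix $v=\cP_2f$. Integration by parts gives
\[
 \int_{X_2}v\,P_2(\chi u)=\int_{X_1}uF,\qquad F=-[P_2,\chi]v+(P_2-P_1)(\chi v).
\]
The function $F$ is flat and does not depend on $u$. If $u=\cP_1f'$, then by \eqref{green} the left side equals
\[
 2i\lambda\int_\Sigma(fSf'-f'Sf)\dd\theta=0 .
\]
By Lemma~\ref{lem-direct}(iii) on $X_1$, it therefore vanishes for every tempered solution $u$. Since $f$ is arbitrary, the same lemma on $X_2$ shows that $W=R_2P_2(\chi u)$ is flat. Take $u'=\chi u-W$.
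\end{proof}

\section{The conformal structure}\label{sec-conformal}

\begin{prop}\label{prop-harmonic}
Let $\varphi_j\in C^\infty(\oX_j)$ be real harmonic functions with $\varphi_1=\varphi_2$ on $\Sigma$. Then $\partial_y\varphi_1=\partial_y\varphi_2$ on $\Sigma$.
\end{prop}

\begin{proof}
Suppose not. Changing the sign of both functions if necessary, we find $\theta_0$ and $c_0>0$ such that
\[
 (\varphi_1-\varphi_2)(\theta_0,y)\ge c_0y\qquad\text{for small }y .
\]
Fix $M\ge1$, and let $z_*$ be the point of the collar with coordinates $(\theta_0,M\tau^{-1}\log\tau)$. Let $u$ be the solution on $X_1$ given by Lemma~\ref{lem-peak} for $\varphi_1$ and $z_*$, and let $D$ be the disc of radius $\tau^{-7}$ in that lemma. For large $\tau$,
\begin{equation}\label{lower}
 \|e^{-\tau\varphi_2}u\|_{L^2(D)}\ge c\,\tau^{c_0M-7}.
\end{equation}
Interior estimates on discs of radius comparable to $y/\tau$ also give
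\begin{equation}\label{upper}
 |u|+|\nabla u|+|\nabla^2u|\le C\tau^Ky^{-K}e^{\tau\varphi_1}\qquad\text{on }\supp\chi,
\end{equation}
with $K$ independent of $M$.

Let $u'$ be the matching solution from Proposition~\ref{prop-match}. We apply Proposition~\ref{prop-carleman} on $X_2$, with a fixed $N$, to the two flat functions
\[
 W=u'-\chi(\tau y)u,\qquad W'=u'-\chi(y)u .
\]
In the collar, $\varrho_2$ is comparable to $y$, and $|\varphi_1-\varphi_2|\le Cy$.

First consider $W$. The function $P_2W$ is supported in $y\le C/\tau$, where $e^{\tau\varphi_1}$ and $e^{\tau\varphi_2}$ are comparable. In the decomposition \eqref{commutator} with $\chi(\tau y)$ in place of $\chi$, the first term is supported where $y$ is comparable to $1/\tau$, and the second has flat coefficients. Using \eqref{upper} and the harmonic weight $\Theta=-\tau\varphi_2$, we get
\begin{equation}\label{W-bound}
 \|\varrho_2^{-N}e^{-\tau\varphi_2}W\|_2\le C\tau^{K_1},
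\end{equation}
with $K_1$ independent of $M$.

For $W'$, choose $A>0$ so that $\varphi_1-\varphi_2-A\varrho_2\le-y$ on $\supp\chi$. The weight $\Theta=-\tau\varphi_2-A\tau\varrho_2$ is subharmonic, because $\Delta\varrho_2=-1$. By \eqref{commutator} and \eqref{upper}, for every $k$,
\[
 |\varrho_2^{2-N}e^{\Theta}P_2W'|\le C_k\tau^Ky^ke^{-\tau y}\le C_k'\tau^{K-k}.
\]
It follows that
\begin{equation}\label{Wprime-bound}
 \|\varrho_2^{-N}e^{-\tau\varphi_2-A\tau\varrho_2}W'\|_2=O(\tau^{-\infty}).
\end{equation}

For large $\tau$ we have $\chi(y)=1$ and $\chi(\tau y)=0$ on $D$, so $u=W-W'$ there. Also $e^{A\tau\varrho_2}\le\tau^{CAM}$ on $D$. Thus \eqref{W-bound} and \eqref{Wprime-bound} give
\[
 \|e^{-\tau\varphi_2}u\|_{L^2(D)}=O(\tau^{K_1}).
\]
If $c_0M>K_1+7$, this contradicts \eqref{lower} as $\tau\to\infty$.
\end{proof}

We now use the theorem of Lassas and Uhlmann \cite{LU}; see also \cite{Belishev}. It concerns two smooth compact connected Riemannian surfaces with the same boundary and the same induced boundary metric. If their Dirichlet-to-Neumann maps for harmonic functions agree, then there is a conformal diffeomorphism between them which is the identity on the boundary.

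On $\Sigma$, the field $\partial_y$ is the inward unit normal for both smooth metrics $x_j^2g_{0,j}$. Proposition~\ref{prop-harmonic} therefore gives a conformal diffeomorphism
\begin{equation}\label{Psi}
 \Psi:\oX_1\longrightarrow\oX_2,\qquad\Psi|_\Sigma=\mathrm{Id}.
\end{equation}

\section{The CGO solutions}\label{sec-cgo}

In this section and the next we work on one surface $X$, with potentials in $L^p(X)$. Fix $\eta\in C_0^\infty(\C)$ with $\eta=1$ on $Z(\oX)$. For $w\in\supp\eta$ and $\tau\ge2$, put
\[
 \Phi=\tfrac12(Z-w)^2,\qquad \mathbf e=e^{i\tau(\Phi+\bar\Phi)}=e^{i\tau\re(Z-w)^2}.
\]
All constants are uniform in $w$ and $\tau$. For $F\in L^p(X)$ define
\begin{equation}\label{K-def}
 K_Fm=\tfrac14T\bigl(\bar{\mathbf e}\,\wt T(\mathbf eFm)\bigr),\qquad
 \wt K_Fm=\tfrac14\wt T\bigl(\bar{\mathbf e}\,T(\mathbf eFm)\bigr).
\end{equation}

\subsection{Operator bounds}

\begin{lem}\label{lem-operator}
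There is $\alpha=\alpha(p)>0$ such that
\[
 \|K_F\|_{L^\infty\to L^\infty}+\|\wt K_F\|_{L^\infty\to L^\infty}\le C\tau^{-\alpha}\|F\|_p .
\]
\end{lem}

\begin{proof}
Let $v\in W^{1,4}(X)$ and $v'\in H^1_0(X)$. Split the integral $\int\bar{\mathbf e}\,vv'\dd A$ with a smooth cutoff to the set $|Z-w|\le\delta$. This set has area $O(\delta^2)$, because $\oX$ is covered by finitely many charts on which $Z$ is injective. In the complementary part, integrate by parts using $\partial\bar{\mathbf e}=-i\tau(Z-w)\bar{\mathbf e}$. We obtain
\[
 \left|\int_X\bar{\mathbf e}\,vv'\dd A\right|\le C(\delta+\tau^{-1}\delta^{-2})\|v\|_{W^{1,4}}\|v'\|_{H^1}.
\]
Taking $\delta=\tau^{-1/3}$ shows that $\|\bar{\mathbf e}v\|_{H^{-1}}\le C\tau^{-1/3}\|v\|_{W^{1,4}}$. Hence $T\bar{\mathbf e}\wt T:L^4\to L^2$ has norm $O(\tau^{-1/3})$.

Fix $p_1\in(1,p)$ and put $t=2p_1/(2-p_1)>2$. By Sobolev embedding, $T\bar{\mathbf e}\wt T$ is uniformly bounded from $L^{p_1}$ to $W^{1,t}$, and in particular to $L^2$. The Riesz--Thorin theorem shows that its norm from $L^p$ to $L^2$ decays like a power of $\tau$. The Gagliardo--Nirenberg inequality bounds the $L^\infty$ norm by a geometric mean of the $L^2$ and $W^{1,t}$ norms. Thus the norm from $L^p$ to $L^\infty$ also decays like a power of $\tau$. This proves the estimate for $K_F$. The proof for $\wt K_F$ is the same.
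\end{proof}

\subsection{The Neumann series}

Let $a$ be holomorphic and $\wt a$ antiholomorphic on $X'$. Suppose that $F$ and $\wt F$, which may depend on $\tau$, have $L^p$ norm $O(\tau^{\alpha/2})$. For large $\tau$, Lemma~\ref{lem-operator} shows that the series
\[
 m=\sum_{j\ge0}K_F^{\,j}a,\qquad \wt m=\sum_{l\ge0}\wt K_{\wt F}^{\,l}\wt a
\]
converge in $L^\infty(X)$. Their sums are uniformly bounded and depend continuously on $w$. Set
\begin{equation}\label{cgo}
 v=e^{i\tau\Phi}m,\qquad \wt v=e^{i\tau\bar\Phi}\wt m .
\end{equation}
Since $m=a+K_Fm$, we have $4\partial(\mathbf e\,\db m)=\mathbf eFm$. Multiplying by the antiholomorphic function $e^{-i\tau\bar\Phi}$ gives $\Delta v=Fv$. In the same way, $\Delta\wt v=\wt F\wt v$. With the harmonic function $\varphi=-\im\Phi$, we have
\begin{equation}\label{cgo-size}
 |v|\le Ce^{\tau\varphi},\qquad|\wt v|\le Ce^{-\tau\varphi},\qquad v\wt v=\mathbf e\,m\wt m .
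\end{equation}

\section{The averaged Born terms}\label{sec-born}

\subsection{A mean-square estimate in the center}

Let $\|\cdot\|_*$ denote the norm of the dual of $H^1(X)$. It dominates the $H^{-1}$ norm.

\begin{lem}\label{lem-mean}
For $F\in L^2(X)$,
\[
 \int_{\supp\eta}\|\mathbf eF\|_*^2\dd^2w\le C\tau^{-2}\log\tau\,\|F\|_2^2 .
\]
\end{lem}

\begin{proof}
Extend test functions from $H^1(X)$ to $H^1(X')$, extend $F$ by zero, and use a partition of unity on charts in which $Z$ is injective. This reduces the claim to $F\in L^2(\C)$ and the norm of $H^{-1}(\C)$. Put $F_\tau=e^{i\tau\re Z^2}F$. Then
\[
 |\widehat{\mathbf eF}(\xi)|=|\widehat{F_\tau}(\xi+2\tau\bar w)|,
\]
so the integral to be estimated is a constant multiple of
\[
 \int_\C|\widehat{F_\tau}(\xi)|^2\int_{\supp\eta}\frac{\mathrm d^2w}{1+|\xi-2\tau\bar w|^2}\dd^2\xi .
\]
The inner integral is $O(\tau^{-2}\log\tau)$, uniformly in $\xi$. Plancherel's theorem finishes the proof.
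\end{proof}

\subsection{A rate at each fixed order}

We allow a different potential at each vertex of a Born term. For $j,l\ge0$, define the multilinear form
\[
 \cB_{j,l}(F_0,\dots,F_{j+l})=\frac\tau\pi\int_\C\eta(w)\int_X\mathbf eF_0\,m_j\,\wt m_l\dd A\dd^2w,
\]
where
\[
 m_j=K_{F_1}\cdots K_{F_j}a,\qquad \wt m_l=\wt K_{F_{j+1}}\cdots\wt K_{F_{j+l}}\wt a .
\]

\begin{prop}\label{prop-born}
There is $\gamma=\gamma(p)>0$ such that, whenever $j+l\ge1$,
\[
 |\cB_{j,l}(F_0,\dots,F_{j+l})|\le C_{j,l}\,\tau^{-\gamma}\prod_{\nu=0}^{j+l}\|F_\nu\|_p .
\]
\end{prop}

\begin{proof}
\noindent\emph{The absolute kernel.}
Fix $p_1\in(1,p)$, and write $\cB_{j,l}$ as a multiple integral using the kernels of $T$ and $\wt T$. By \eqref{J}, the integral converges absolutely for $F_\nu\in L^{p_1}$, so we may integrate in $w$ first. The outer variable carries a factor $\mathbf e$. Each operator in \eqref{K-def} adds one variable carrying $\bar{\mathbf e}$ and one carrying $\mathbf e$. The signs of the phases therefore have sum one. By \eqref{signed}, the integral in $w$, including the factor $\tau/\pi$, is bounded independently of $\tau$ and of all the spatial variables. Applying \eqref{J} once for each operator gives
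\begin{equation}\label{born-absolute}
 |\cB_{j,l}|\le C_{j,l}\prod_\nu\|F_\nu\|_{p_1}.
\end{equation}

\smallskip\noindent\emph{Bounded potentials.}
Suppose that $\|F_\nu\|_\infty\le1$ for all $\nu$. The operators $K_{F_\nu}$ and $\wt K_{F_\nu}$ are then uniformly bounded from $L^2$ to $H^1$. For the innermost Cauchy transform we use instead its boundedness from $H^{-1}$ to $L^2$. For $j\ge1$ and $l\ge1$, respectively, this gives
\[
 \|m_j\|_{H^1}\le C_j\|\mathbf eF_ja\|_*,\qquad
 \|\wt m_l\|_{H^1}\le C_l\|\mathbf eF_{j+l}\wt a\|_* .
\]
If both indices are positive, the integral over $X$ is bounded by
\[
 C_{j,l}\|\mathbf eF_ja\|_*\|\mathbf eF_{j+l}\wt a\|_* .
\]
If $l=0$, we pair $m_j\in H^1$ with $\mathbf eF_0\wt a$ and get the bound $C_j\|\mathbf eF_ja\|_*\|\mathbf eF_0\wt a\|_*$. The case $j=0$ is symmetric. In every case, the Cauchy--Schwarz inequality in $w$ and Lemma~\ref{lem-mean} give $|\cB_{j,l}|\le C_{j,l}\tau^{-1}\log\tau$. By homogeneity,
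\begin{equation}\label{born-bounded}
 |\cB_{j,l}|\le C_{j,l}\,\tau^{-1/2}\prod_\nu\|F_\nu\|_\infty .
\end{equation}

Multilinear complex interpolation \cite[Theorem~4.4.1]{BL} between \eqref{born-absolute} and \eqref{born-bounded} proves the proposition, with $\gamma=\frac12(1-p_1/p)$.
\end{proof}

\subsection{Potentials of growing norm}

Fix an integer $n>2/\alpha$, and then a number $\eps$ with
\begin{equation}\label{eps}
 0<\eps<\min\{\alpha/2,\ \gamma/n\}.
\end{equation}

\begin{prop}\label{prop-limit}
Let $F_0\in L^p(X)$ be fixed, and let $F,\wt F$ depend on $\tau$, with $\|F\|_p+\|\wt F\|_p=O(\tau^\eps)$. Then the solutions \eqref{cgo} satisfy
\[
 \lim_{\tau\to\infty}\frac\tau\pi\int_\C\eta(w)\int_XF_0\,v\wt v\dd A\dd^2w=\int_XF_0\,a\wt a\dd A .
\]
\end{prop}

\begin{proof}
The Neumann series converge uniformly in $w$. Hence the expression under the limit equals
\[
 \sum_{j,l\ge0}\cB_{j,l}(F_0,F,\dots,F,\wt F,\dots,\wt F),
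\]
where $F$ occurs $j$ times and $\wt F$ occurs $l$ times. By Lemma~\ref{lem-operator}, the terms with $j+l\ge n$ contribute at most
\[
 C\tau\sum_{k\ge n}(k+1)(C\tau^{-\alpha/2})^k=O(\tau^{1-n\alpha/2})=o(1).
\]
By Proposition~\ref{prop-born}, each of the finitely many terms with $1\le j+l<n$ is $O(\tau^{n\eps-\gamma})=o(1)$. Finally,
\[
 \cB_{0,0}(F_0)=\int_XF_0\,a\wt a\,(E_\tau\eta)\circ Z\dd A .
\]
This has the stated limit by Lemma~\ref{lem-average}, since $\eta\circ Z=1$ on $X$.
\end{proof}

\section{Completion of the proof}\label{sec-final}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Pull back $(g_2,V_2)$ by the map \eqref{Psi}. This does not change the scattering matrix. We may thus assume that both pairs live on one surface $X$ and have the same conformal structure. Use the same $Z$, $\varrho$, and collar coordinates for both, so that $P_j=-\Delta+q_j$. We must show that $Q=q_1-q_2$ vanishes. By Proposition~\ref{prop-flat}, $Q\in\cF$.

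\smallskip\noindent\emph{Orthogonality.}
Let $u_1,u_2$ be tempered solutions of the two equations. Proposition~\ref{prop-match} gives a solution $u_1'$ of $P_2u_1'=0$ such that $u_1'-u_1$ is flat. Since $P_2(u_1'-u_1)=Qu_1$, integration by parts yields
\begin{equation}\label{orthogonality}
 \int_XQ\,u_1u_2\dd A=0 .
\end{equation}

\smallskip\noindent\emph{Truncation.}
With $\eps$ as in \eqref{eps}, set
\[
 \delta=\tau^{-\eps/2},\qquad F=q_1\mathbf 1_{\{\varrho>\delta\}},\qquad\wt F=q_2\mathbf 1_{\{\varrho>\delta\}} .
\]
Then $\|F\|_p+\|\wt F\|_p=O(\delta^{-2})=O(\tau^\eps)$. Let $v,\wt v$ be the corresponding solutions \eqref{cgo}. Choose $N$ large enough for Proposition~\ref{prop-carleman} to apply to both operators, and so that $(N-2)\eps/2\ge3$. We have $P_1v=q_1\mathbf 1_{\{\varrho\le\delta\}}v$. For large $\tau$, \eqref{cgo-size} therefore gives
\[
 \|\varrho^Ne^{-\tau\varphi}P_1v\|_2\le C\delta^{N-2}\le C\tau^{-3}.
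\]
Apply Lemma~\ref{lem-solve} with $\Theta=\tau\varphi$, and argue in the same way for $\wt v$ with $\Theta=-\tau\varphi$. We obtain tempered solutions $u_1=v-r$ and $u_2=\wt v-\wt r$, where
\[
 |r|\le C\tau^{-2}\varrho^{1-N}e^{\tau\varphi},\qquad
 |\wt r|\le C\tau^{-2}\varrho^{1-N}e^{-\tau\varphi}.
\]
The function $\varrho^{-2N}Q$ is integrable because $Q$ is flat. Substituting $u_1,u_2$ into \eqref{orthogonality}, we conclude that
\begin{equation}\label{approximate}
 \int_XQ\,v\wt v\dd A=O(\tau^{-2}),\qquad\text{uniformly for }w\in\supp\eta .
\end{equation}

\smallskip\noindent\emph{Averaging.}
Multiply \eqref{approximate} by $\tau\eta(w)/\pi$ and integrate in $w$. Proposition~\ref{prop-limit} gives
\[
 \int_XQ\,a\wt a\dd A=0
\]
for all holomorphic $a$ and antiholomorphic $\wt a$ on $X'$. The span of the products $a\wt a$ is an algebra which contains the constants and is closed under conjugation. It separates points, because holomorphic functions separate the points of an open Riemann surface. By the Stone--Weierstrass theorem, it is dense in $C(\oX)$. Hence $Q=0$, which is \eqref{gauge}.
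\end{proof}

\begin{proof}[Proof of Corollary~\ref{main-cor}]
A conformal map that preserves the area measure is an isometry. Since $E\ne0$, part (a) follows from \eqref{gauge}.

A conformal automorphism of $\oX$ which fixes $\Sigma$ pointwise preserves orientation, so it is holomorphic. It is the identity, because each holomorphic function is determined by its boundary values and these functions separate points. This proves (b).

The same observation shows that the maps $\Psi$ obtained at two energies coincide. Subtracting the two identities \eqref{gauge} gives $\Psi^*\mathrm{dvol}_{g_2}=\mathrm{dvol}_{g_1}$, and (c) follows.
\end{proof}

\section*{AI use disclosure statement}
This paper was written by an AI system. Its proofs have not been formally verified.

\end{document}
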